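\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\la}{\lessapprox}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title{Rigidity of non-radiating waves with several centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\Box u+F(u)=0$ on $\R^{1+3}$, for any smooth $F$ with a zero of odd order at least five at the origin. We prove that a bounded solution which is localized near finitely many timelike rays, and which does not radiate, is a single travelling wave, provided the leading term of its far field is static. This proviso holds automatically for solutions with a Coulomb tail. It follows that multi-solitons with any number of solitons, of arbitrary profiles, must radiate if one soliton is charged. If all are neutral, the same holds under a condition on the rate of convergence.
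\end{abstract}

\maketitle

\section{Introduction}

This paper proves a uniqueness theorem from null infinity for nonlinear waves made of several moving lumps. The underlying question, which goes back at least to Papapetrou \cite{Pap}, is whether a field that does not radiate has to be stationary.

Alexakis, Schlue and Shao \cite{ASS} proved unique continuation from infinity for waves that vanish there to infinite order, and Alexakis and Schlue \cite{ASc} applied this to time-periodic vacuum spacetimes. Alexakis and Shao \cite{AS} showed that a finite order suffices for certain globally regular waves; see also \cite{LRY}. These theorems conclude that a wave is zero, and their hypotheses exclude the $|x|^{-1}$ field of a particle at rest.

Fields with such tails have mostly been studied for the energy-critical equation. Radial non-radiating solutions were classified in \cite{DKM13,CDKM}, and radial collisions were shown to be inelastic in \cite{DKM23,JL}. Without symmetry, a single compact lump is a travelling wave under a nondegeneracy assumption \cite{DKM16}. On the other hand, the solutions that do not radiate outside a cone form an infinite-dimensional manifold \cite{CL}, so some information from the interior must be used.

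The closest results for lumps with different velocities are due to Martel and Merle \cite{MM18,MM25}. In five dimensions, they construct multi-solitons of ground states and prove that these radiate, under a non-cancellation condition on the parameters. In three dimensions, Kadar \cite{Kad} constructed multi-solitons without outgoing radiation for $F=u^5$ and $F=u^7-u^9$.

We work in three dimensions with a general nonlinearity. We assume no smallness, symmetry, nondegeneracy or non-cancellation, and the lumps need not be solitons. The conclusion is a classical counterpart of the principle that scattering implies production \cite{Aks}.

\subsection{The Main Results}

Let $\Box=-\partial_t^2+\Delta$, and consider
\begin{equation}\label{eq}
\Box u+F(u)=0,\qquad F\in C^\infty(\R),\quad F(u)=c_pu^p+O(u^{p+1}),
\end{equation}
where $c_p\ne0$ and $p=2q+1\ge5$. We write $X=(t,x)$ and $\nabla=\nabla_{t,x}$.

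Fix distinct velocities $\xi_1,\dots,\xi_N$ with $|\xi_j|<1$, and put $\gamma_j=(1-|\xi_j|^2)^{-1/2}$. Let $(t_j,x_j)$ be inertial coordinates in which the line $x=\xi_jt$ is $x_j=0$, and let $r_j=|x_j|$. The future half of this line is the \emph{$j$-th ray}. Set
\[
v=t+|x|,\qquad \U_T=\{v>T\},\qquad d=1+\min_j|x-\xi_jt|,\qquad \varrho=\min(d,v).
\]
Thus $\U_T$ is the complement of a solid past light cone. We write $A\la B$ if $A\le C_\epsilon v^\epsilon B$ for every $\epsilon>0$. For functions of a single large parameter, that parameter replaces $v$.

\subsubsection{Non-Radiating Waves}

The absence of radiation is expressed by
\begin{align}
\lim_{t\to+\infty}\int_{|x|>t-A}|\nabla u|^2\,dx&=0\quad\text{for all }A,\label{Rp}\\
\liminf_{t\to-\infty}\int_{|x|>|t|+T}|\nabla u|^2\,dx&=0.\label{Rm}
\end{align}
The second condition concerns only a neighborhood of spatial infinity in past null infinity.

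\begin{definition}
A \emph{multipole wave of order $k\ge1$} is a sum $\phi=\sum_j\phi_j$, with
\begin{equation}\label{mult}
\phi_j=\sum_{l=0}^{k-1}H_{jl}(\partial_{x_j})\frac{(t_j+r_j)^{l+1-k}}{r_j},
\end{equation}
where $H_{jl}$ is a harmonic homogeneous polynomial of degree $l$. It is \emph{static} if only the terms $l=k-1$ occur, that is, if $\phi=\sum_jH_j(x_j)r_j^{1-2k}$ with $H_j$ harmonic and homogeneous of degree $k-1$.
\end{definition}

\begin{theorem}\label{thm1}
Let $T\ge1$. Suppose $u\in L^\infty(\U_T)$ is a solution of \eqref{eq} with locally finite energy, which satisfies \eqref{Rp}, \eqref{Rm} and $|u|\la d^{-1}$. Then either $u\equiv0$, or there is a multipole wave $\phi\ne0$ of some order $k$ such that $R^ku(RX)\to\phi(X)$ as $R\to\infty$, for $X\in\U_0$ off the rays.

If $\phi$ is static, then $u=Q(x_j)$ for a single $j$, where $\Delta Q+F(Q)=0$. In particular, $u$ is a travelling wave if $u(0,x)$ is not $o(|x|^{-1})$, or if $N=1$.
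\end{theorem}

\begin{remark}
The bound $|u|\la d^{-1}$ allows arbitrary internal motion of each lump, bound clusters of lumps, and the logarithmic drift caused by Coulomb forces.
\end{remark}

\subsubsection{Multi-Solitons}

A \emph{soliton} is a nonzero solution of $\Delta Q+F(Q)=0$ with $|Q|\lesssim\jx^{-1}$. Its \emph{charge} is
\[
c(Q)=\lim_{|x|\to\infty}|x|Q(x)=\frac1{4\pi}\int F(Q).
\]
Every positive soliton of the equations treated in \cite{Kad} is charged.

Assume now that $|F'(u)|\lesssim u^4$. For bounded solutions this is no restriction, since $F$ can be truncated. Let $u$ be a solution for large $t$, with $\nabla u\in C_tL^2$ and $u\in L^5_{t,\mathrm{loc}}L^{10}$. We call $u$ a \emph{multi-soliton} if there are $C^1$ curves $y_j$ with $\dot y_j\to\xi_j$, and solitons $Q_{j,\tau}$ with $|Q_{j,\tau}|\le C\jx^{-1}$, such that
\[
\mathfrak e(\tau):=\|\nabla(u-U_\tau)(\tau)\|_{L^2}\longrightarrow0\quad\text{as }\tau\to+\infty.
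\]
Here $U_\tau$ is the sum of the travelling waves with profiles $Q_{j,\tau}$ and velocities $\xi_j$ that are centered at $y_j(\tau)$ at time $\tau$. By small data theory, $u$ extends to $\U_T$ for large $T$.

\begin{theorem}\label{thm2}
Let $u$ be a multi-soliton with $N\ge2$. Assume one of the following:
\begin{itemize}
\item[(a)] $\liminf c(Q_{1,\tau})>0$, or $\limsup c(Q_{1,\tau})<0$.
\item[(b)] For some integer $k\ge2$, we have $|Q_{j,\tau}|\le C\jx^{-k}$ for all $j$,
\[
\liminf_{\tau\to\infty}\ \limsup_{|x|\to\infty}|x|^k|Q_{1,\tau}(x)|>0,\qquad \mathfrak e(\tau)=o(\tau^{\frac12-k}).
\]
\end{itemize}
Then, for every large $T$,
\[
\liminf_{t\to-\infty}\int_{|x|>|t|+T}|\nabla u|^2\,dx>0.
\]
In particular, $u$ is not a multi-soliton as $t\to-\infty$: the collision is inelastic.
\end{theorem}

\begin{remark}
In case (a) there is no condition on the rate or on the other solitons. In case (b), $k$ is the order of the slowest tail. The field of one soliton at another is then $O(\tau^{-k})$, which is smaller than the required rate.
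\end{remark}

\begin{remark}
Two cases remain open. The first is that of a non-static $\phi$ in Theorem \ref{thm1}. This can only occur if $k\ge2$ and at least two lumps carry time-dependent multipoles whose radiation cancels exactly. The second is that of solitons whose scales tend to $0$ or $\infty$.
\end{remark}

\subsection{The Main Estimates}

Both theorems are false for a system of two uncoupled equations, so the proof has to detect the interaction.

In Section \ref{sec2}, we show that a non-radiating wave is smooth at the scale of the distance to the lumps. This rules out narrow beams sent from one lump to another. We then extract the leading term $\phi$ by a scaling argument, in the spirit of \cite{BVW}. As in \cite{MM18}, the witness for radiation is a polynomial tail. The source $\phi^p$ emits a tail with an angular profile $K$. The lumps could cancel it, but whatever their internal dynamics, they can only cancel profiles that are rational up to logarithms.

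In Section \ref{sec3}, we continue $K$ to complex null directions and find a square-root branch point, unless $\phi$ has a single center. The tools are those of the theory of Feynman integrals \cite{Pham}. The lumps that $\phi$ does not see are found by repeating the argument for $\partial_tu$, whose leading term need not be static. Here we use a non-rationality statement related to that of \cite{EKS} for the Dirichlet problem.

In Section \ref{sec4}, we conclude that $\partial_tu$ vanishes to infinite order, and we apply the Carleman estimate of \cite{AS}.

\section{Global Estimates}\label{sec2}

Throughout this section, $u$ is as in Theorem \ref{thm1}. Estimates are understood on $\U_{T'}$ for any $T'>T$. In Sections \ref{s21} and \ref{s22}, we allow the lines to be replaced by $C^1$ curves $x=y_j(t)$, $t\in\R$, with $\sup|\dot y_j|<1$ and $\dot y_j\to\xi_j$. We put $d_j=1+|x-y_j(t)|$ and $d=\min_jd_j$.

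We often use the following interpolation principle. Suppose that $|\nabla^mz|\la B\rho^{-m}$ for all $m$, and that $\delta/B$ is at least a negative power of $v$. If $z$ is $\la\delta$ when tested against functions at scale $\rho$ (with bounds in terms of finitely many derivatives), then $|\nabla^mz|\la\delta\rho^{-m}$. This follows by mollifying at scale $\rho v^{-\epsilon}$ with a kernel having many vanishing moments.

\subsection{The Preliminary Estimates}\label{s21}

For $\omega\in\Sph^2$, define
\[
\A g(t,x)=\frac1{4\pi}\int\frac{g(t+|y-x|,y)}{|y-x|}\,dy,\qquad \Rad g(s,\omega)=\int g(s+\omega\cdot y,y)\,dy.
\]
The future light cone with vertex $X$ is a $1$-Lipschitz graph over $\R^3$. It meets the $j$-th curve at one point $(t_*,y_*)$, and $t_*\simeq v(X)$ when $v(X)$ is large. On the cone, $d_j\simeq\langle y-y_*\rangle$ and $v(X)\le v\lesssim v(X)+d$. The same is true of the hyperplane $t-\omega\cdot x=s$, with $s$ in place of $v(X)$. Hence, for $c\ge0$ and $0\le\theta\le1$,
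\begin{equation}\label{basic}
|g|\la v^{-c}d^{-5}\mathbf 1_{d\ge v^\theta}\quad\Longrightarrow\quad|\A g|\la v^{-c-2\theta}d^{-1},\quad|\Rad g|\la s^{-c-2\theta}.
\end{equation}
If $\theta=0$, we may replace $d^{-5}$ by $d^{-4}$. By dominated convergence, for such $g$,
\begin{equation}\label{radfield}
4\pi r\,\A g(s-r,-r\omega)\longrightarrow\Rad g(s,\omega)\quad\text{as }r\to\infty.
\end{equation}

\begin{lemma}\label{pre}
We have $u=\A F(u)$, $\partial_s\Rad F(u)=0$ for $s>T$, and $|\nabla^mu|\la d^{-1}$ for all $m$.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(\U_T)$, and let $\Phi$ solve $\Box\Phi=-\varphi$ and vanish in the past. Then $\Phi$ is supported in some shell $||x|-t|\le A$, with $\Phi=O(t^{-1})$ and $(\partial_t+\partial_r)\Phi=O(t^{-2})$. Apply Green's formula on $t<t_1$. After one integration by parts in $r$, the boundary term $\int(u\Phi_t-u_t\Phi)\,dx$ tends to zero by \eqref{Rp}. This gives $u=\A F(u)$. The second claim follows from \eqref{radfield} and \eqref{Rm}.

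For small balls $B$ of fixed radius, the energy inequality gives
\[
\|u\|_{H^{m+1}(B)}\lesssim\sum_{B'}\|F(u)\|_{H^m(B')},
\]
where the balls $B'$ cover the future cone of $B$. Moser's inequality gives
\[
\|F(u)\|_{H^m(B')}\lesssim\|u\|_{L^\infty(B')}^4\|u\|_{H^m(B')}.
\]
Since $\sum_{B'}d^{-4}$ converges, induction yields $|\nabla^mu|\la1$. The $C^m$ form of Moser's inequality then gives $|\nabla^mF(u)|\la d^{-4}$, and \eqref{basic} concludes the proof.
\end{proof}

\subsection{The Regularity Estimate}\label{s22}

\begin{proposition}\label{reg}
For all $m$, we have $|\nabla^mu|\la d^{-1}\varrho^{-m}$.
\end{proposition}

\subsubsection{Proof of Proposition \ref{reg}}

Let $P(\theta)$ be this statement with $\varrho$ replaced by $\min(d,v^\theta)$. We know $P(0)$. Since losses of $v^\epsilon$ are allowed, it suffices to show that $P(\theta_0)$ implies $P(\theta_1)$, where $\theta_1=(1+3\theta_0)/4<1$. We may assume $v$ is large.

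Fix an integer $M$ and $\theta\in(\theta_0,\theta_1]$. Put $\rho=v^\theta$ and $\kappa=\theta-\theta_0$. Consider the statement
\[
Z(\nu):\qquad\sum_{m\le M}\rho^m|\nabla^mu|\la v^\nu d^{-1}\quad\text{on }\{d\ge C\rho\},\text{ for some }C.
\]
It holds for $\nu=M$. We will show that $Z(\nu)$ implies $Z(\max(\nu-\theta,1))$ for $\nu\ge1$. Then $Z(1)$ holds for all $M$, and interpolation with $m=0$ gives $|\nabla^mu|\la d^{-1}\rho^{-m}$ on $\{d\ge v^{\theta+\epsilon}\}$. As $\theta$ is arbitrary, this proves $P(\theta_1)$.

Assume $Z(\nu)$. Using cutoffs that are smooth at scale $t^\theta$, write $F(u)=e+\sum_jg_j$, where $g_j$ is supported in $d_j\lesssim\rho$, and $e$ is supported where $Z(\nu)$ applies. Let $\nu'=\max(\nu-2\theta,0)$. Moser's inequality on balls of radius $\simeq\rho$ and \eqref{basic} give, for $m\le M$,
\begin{equation}\label{ebound}
|\nabla^m\A e|\la v^{\nu'-m\theta}d^{-1},\qquad|\partial_s^m\Rad e|\la s^{\nu'-m\theta}.
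\end{equation}
The radiation pattern of the $j$-th lump is
\[
G_j^m(\tau,\omega)=(\partial_s^m\Rad g_j)(\tau-\omega\cdot y_j(\tau),\omega)=\int(\partial_t^mg_j)(\tau+\omega\cdot z,y_j(\tau)+z)\,dz.
\]
Each $\omega$-derivative produces a factor $z\,\partial_t$. So $P(\theta_0)$ gives $|\partial_\omega^iG_j^m|\la\tau^{i\kappa}$. By interpolation on the sphere,
\begin{equation}\label{ang}
|G_j^m|\la\tau^c\quad\Longrightarrow\quad|\partial_\omega^iG_j^m|\la\tau^{c+i\kappa}.
\end{equation}

\begin{lemma}\label{pw}
Let $\Pi\in C^1(\Sph^2)$ and $d_j(X)\ge2$. Then
\[
\Big|\int\Pi(\omega)(\partial_s^{m+1}\Rad g_j)(t-\omega\cdot x,\omega)\,d\omega\Big|\lesssim\frac1{d_j(X)}\sup\big(|\Pi G_j^m|+\vartheta|\partial_\omega(\Pi G_j^m)|\big).
\]
The supremum is over the $(\tau,\omega)$ with $\omega\in\operatorname{supp}\Pi$ and $\tau-\omega\cdot y_j(\tau)=t-\omega\cdot x$. The number $\vartheta$ bounds the angle between $\omega$ and $y_j(\tau)-x$ on this set.
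\end{lemma}

\begin{proof}
Let $z=y_j(\tau)-x$ and $a=\Pi\,(1-\omega\cdot\dot y_j)G_j^m$. Let $\bar a(\tau,c)$ be the azimuthal integral of $a$ over the circle $\omega\cdot z=c|z|$. The integral in question is
\[
\int\!\!\int_{-1}^1\bar a(\tau,c)\,\delta'(t-\tau+c|z|)\,dc\,d\tau.
\]
Integrate by parts in $c$. The boundary terms are $O(|a|/|z|)$. What remains is $-\int|z|^{-2}\partial_c\bar a\,d\tau$, evaluated at $c=(\tau-t)/|z|$. Here $|z|\simeq d_j(X)$, $dc/d\tau\simeq|z|^{-1}$, and $|\partial_c\bar a|\lesssim(1-c^2)^{-1/2}\sup|\partial_\omega a|$.
\end{proof}

\begin{lemma}\label{sepa}
For $m\le M$, we have $|G_j^m|\la\tau^{\nu'-m\theta}$.
\end{lemma}

\begin{proof}
The case $m=0$ is known, and we use induction. Let $\Pi$ be a mollifier on the sphere, at scale $\tau^{-\kappa-\epsilon}$ about $\omega_0$, with many vanishing moments. Then $G_j^m(\tau,\omega_0)$ equals $\int\Pi\,G_j^m(\tau,\omega)\,d\omega$ up to any prescribed negative power of $\tau$. For $m\ge1$, Lemma \ref{pre} gives
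\[
\partial_s^m\Rad g_j=-\partial_s^m\Rad e-\sum_{i\ne j}\partial_s^m\Rad g_i.
\]
The first term is controlled by \eqref{ebound}. To the others, apply Lemma \ref{pw} at $X=(\tau,y_j(\tau))$, where $d_i\simeq\tau$. By \eqref{ang}, they contribute $\la\tau^{-1+3\kappa+\nu'-(m-1)\theta}$. This suffices, because $1-3\kappa\ge\theta$.
\end{proof}

It remains to recover $\A g_j$ from its pattern. Fix $X$ with $d\ge C'\rho$, where $C'$ is large. Let the future cone of $X$ meet the $j$-th curve at $(t_*,y_*)$. With $c_0$ small, put
\[
r=|x-y_*|,\qquad\sigma=c_0\min(r,v),\qquad\lambda(\omega)=\frac{r+\omega\cdot(x-y_*)}\sigma.
\]
Let $\Pi$ be a smooth function of $\lambda$, equal to $1$ for $\lambda\le1$ and to $0$ for $\lambda\ge2$. Consider
\[
k(t',x')=\int\Pi(\omega)\,\delta'\big(t_*-t'+\omega\cdot(x'-y_*)-\sigma\lambda(\omega)\big)\,d\omega,
\]
so that $\int kg=\int\Pi\,\partial_s\Rad g(t-\omega\cdot x,\omega)\,d\omega$. The curve is uniformly timelike. So on the support of $g_j$, the argument of $\delta'$ can vanish only if $t_*-t'\simeq\sigma\lambda$, up to $O(\rho)$. Let $c_1$ be small, and work near this support.

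Where $t_*-t'\le2c_1\sigma$, only $\lambda<1$ contributes, and $\Pi$ may be replaced by $1$. The integral is then explicit: $k$ is $8\pi^2$ times the kernel of $\A$.

Where $t_*-t'\ge c_1\sigma$, the kernel of $\A$ vanishes and only $\lambda\simeq1$ contributes. Integrate in $\lambda$ first. We have $d\omega=\sigma r^{-1}d\lambda\,d\varphi$, and the argument of $\delta'$ has $\lambda$-derivative $\simeq-\sigma$. Hence $|\nabla^mk|\lesssim r^{-1}\sigma^{-1-m}$, and $k$ vanishes unless $t_*-t'\lesssim\sigma$.

Apply this decomposition of $k$ to $\nabla^mg_j$, and integrate by parts in the smooth part. That part contributes $\la r^{-1}\sigma^{-m}$. For the plane wave integral, use Lemma \ref{pw} with $\vartheta\simeq(\sigma/r)^{1/2}$, so that $\vartheta|\partial_\omega\Pi|\lesssim1$. With \eqref{ang} and Lemma \ref{sepa}, we obtain
\[
|\nabla^m\A g_j|\la d^{-1}v^{\nu'+\kappa-m\theta}.
\]
Since $\nu'+\kappa\le\max(\nu-\theta,1)$, this and \eqref{ebound} complete the proof. \qed

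\subsection{The Leading Term}

From now on the curves are the lines $x=\xi_jt$. Let $S^\kappa$ be the class of functions with
\[
|\nabla^mw|\la d^{-1}\varrho^{1-\kappa-m}\quad\text{for all }m.
\]
Near the rays, multipole waves are understood to be cut off to $d\ge2$ when we measure them in these classes. We consider $w$ satisfying
\begin{equation}\label{lin}
w=\A(Vw),\qquad\partial_s\Rad(Vw)=0,\qquad|\nabla^mV|\la d^{-4}\varrho^{-m}.
\end{equation}
These conditions are Lorentz invariant, after enlarging $T$. They hold for $w=u\in S^1$ with $V=F(u)/u$, and for $w=\partial_tu\in S^2$ with $V=F'(u)$.

\begin{proposition}\label{lead}
Let $\kappa\ge1$ be an integer, and let $w\in S^\kappa$ satisfy \eqref{lin}. Then $w-h\in S^{\kappa+1}$ for a multipole wave $h$ of order $\kappa$. If at most one of the $h_j$ contains terms with $l<\kappa-1$, then $h$ is static.
\end{proposition}

Let $\chi_j$ be cutoffs, homogeneous of degree zero, to disjoint narrow cones around the rays. Put $b_j(\omega)=\gamma_j(1-\xi_j\cdot\omega)$, and define $\omega_j\in\Sph^2$ by
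\[
t-\omega\cdot x=b_j\,(t_j-\omega_j\cdot x_j).
\]
Note that $b_j\omega_j$ is affine in $\omega$. For $f$ homogeneous of degree $-m-2$, $m\ge3$, define its \emph{tail} by
\begin{equation}\label{K}
K[f](\omega)=\int_{\Sph^3}\Big(1-\sum_j\chi_j\Big)f(X)\,(t-\omega\cdot x)_+^{m-2}\,dX.
\end{equation}
We call the tail \emph{elementary} if it has the form
\begin{equation}\label{elem}
\sum_j\big(P_j\log b_j+P_j'\,b_j^{-n}\big),
\end{equation}
where $P_j,P_j'$ are polynomials in $\omega$ and $\deg P_j\le m-2$.

\begin{proposition}\label{tail}
Let $f$ be homogeneous of degree $-m-2$, with $|f|\lesssim r_j^{-m-2}$ on $\operatorname{supp}\chi_j$. Suppose that $g$ is locally bounded, that $\partial_s\Rad g=0$, and that on $\{d\ge2\}$,
\[
|f|\lesssim d^{-5}\varrho^{3-m},\qquad|g-f|\la d^{-5}\varrho^{2-m},
\]
while $|g|\la1$ on $\{d\le2\}$. Then $K[f]$ is elementary.
\end{proposition}

\subsubsection{Multipole Sources}

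For a distribution $G(s)$, write $G=O^*(s^{-L})$ if $|\int G(Rs)\varphi(s)\,ds|\la R^{-L}$ for $\varphi\in C_c^\infty(1,2)$, where for each $\epsilon$ the constant involves finitely many derivatives of $\varphi$.

Fix $L\ge1$. Let $\mathcal T\Phi$ be the sum over $j$ of $\chi_j$ times the Taylor polynomial of $\Phi$ in $x_j$ of degree $L-1$. Suppose $|g|\la d^{-2-L}$ near the rays, so that the moments $\int\chi_jg\,x_j^\alpha\,dx_j$ with $|\alpha|<L$ are $\la1$. If $\Box\Phi=0$ near the rays, then Laplacians of $\Phi$ can be traded for time derivatives. Therefore
\begin{equation}\label{moments}
\int g\,\mathcal T\Phi=\sum_{j,H}\int M_{jH}(t_j)\,H(\partial_{x_j})\Phi|_{x_j=0}\,dt_j,\qquad M_{jH}=O^*(1).
\end{equation}
Here $H$ runs over a basis of harmonic homogeneous polynomials, of degrees $l<L$. For $\Phi=\varphi(t-\omega\cdot x)$, the right side is $\int\varphi(s)E(s,\omega)\,ds$, where
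\begin{equation}\label{E}
E(s,\omega)=\sum_{j,H}b_j^{-1}H(\omega_j)\,G_{jH}(s/b_j),\qquad G_{jH}=M_{jH}^{(l)}.
\end{equation}
Finally, if $\Phi=\varphi((t-\omega\cdot x)/R)$, then $|\Phi-\mathcal T\Phi|\lesssim\min(1,(d/R)^L)$, and so
\begin{equation}\label{taylor}
|g|\la d^{-5}\varrho^{2-L}\quad\Longrightarrow\quad\Big|\int g\,(\Phi-\mathcal T\Phi)\Big|\la R^{1-L}.
\end{equation}

\begin{lemma}\label{sep}
Suppose $E=K_0(\omega)+s^{-n}K(\omega)+O^*(s^{-L})$ uniformly in $\omega$, where either $K=0$, or $n$ is an integer with $0<n<L$. Then $K$ has the form \eqref{elem}, with $\deg P_j\le n-1$. If $K=0$, then
\[
G_{jH}=c_{jH}^0+\sum_{l<\sigma<L}c_{jH}^\sigma s^{-\sigma}+O^*(s^{-L}),
\]
where the $\sigma$ are integers, and $\sum_{j,H}c_{jH}^\sigma b_j^{\sigma-1}H(\omega_j)=0$ for each $\sigma\ge1$.
\end{lemma}

\begin{proof}
We first note an algebraic fact. Suppose that, for polynomials $R_{jc}$,
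\begin{equation}\label{alg}
\sum_j\sum_{c\ge0}b_j^{\sigma-1}R_{jc}(\omega_j)\log^c(s/b_j)=0.
\end{equation}
Extend this by homogeneity to the complex null cone, on which the $b_j$ are linear forms with distinct irreducible zero sets. Near a generic zero of $b_j$, the other terms are holomorphic, so the $j$-th term is too. A nonzero harmonic homogeneous polynomial does not vanish on the complex cone $x\cdot x=0$. Hence $R_{jc}=0$ on the sphere, unless $c=0$, $\sigma$ is an integer, and $R_{j0}$ has degree at most $\sigma-1$.

Let $\mathcal D=s\partial_s$. We have $\mathcal D(\mathcal D+n)E=O^*(s^{-L})$. All $\omega$-derivatives of $E$ are $O^*(1)$. By interpolation, the first bound therefore holds for all $\omega$-derivatives too. At a fixed $\omega_0$, these derivatives form a system of equations for the functions $G_{jH}(s/b_j(\omega_0))$, whose coefficients are polynomials in $\mathcal D$. For non-integer $\sigma$, the analytic functions $b_j^{\sigma-1}H(\omega_j)$ are linearly independent, by the fact above. So some maximal minor of the system is a nonzero polynomial. By Cramer's rule, $P(\mathcal D)G_{jH}=O^*(s^{-L})$ for a polynomial $P\ne0$.

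Solving this equation, $G_{jH}$ is a finite sum of terms $s^{-\sigma}\log^cs$ with $\operatorname{Re}\sigma<L$, up to $O^*(s^{-L})$. Insert this into \eqref{E}. For each $\sigma$, the left side of \eqref{alg} must equal $K_0$ if $\sigma=0$, $K$ if $\sigma=n$, and zero otherwise. In the first two cases, differentiate in $\log s$ before using the fact above. This gives $R_{jc}=0$ for $c\ge2$ and $\deg R_{j1}\le\sigma-1$. All the claims follow.
\end{proof}

\subsubsection{Proof of Proposition \ref{tail}}

Take $L=m$. By \eqref{taylor} applied to $g-f$, and a direct estimate on $\{d\le2\}$, we may replace $g$ by $f$ in $\int g(\Phi-\mathcal T\Phi)$, with an error $\la R^{1-m}$. Now use polar coordinates in $\R^4$. The operator $\mathcal T$ commutes with dilations, and it acts on the polynomial $(t-\omega\cdot x)^{m-2}$ as multiplication by $\sum\chi_j$. So for $\Phi=\varphi(t-\omega\cdot x)$,
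\[
\int f\,(\Phi-\mathcal T\Phi)=K[f](\omega)\int\varphi(s)s^{1-m}\,ds.
\]
Thus $E=\Rad g-s^{1-m}K[f]+O^*(s^{-m})$, and Lemma \ref{sep} applies. \qed

\subsubsection{Proof of Proposition \ref{lead}}

Take $g=Vw$ and $L=\kappa$. By \eqref{taylor}, Lemma \ref{sep} applies with $K=0$. Integrating $l$ times and using $M_{jH}=O^*(1)$, we find
\[
M_{jH}=\sum_{l\le\sigma<\kappa}\tilde c_{jH}^\sigma s^{l-\sigma}+O^*(s^{l-\kappa}).
\]
Let $X$ satisfy $d\ge cv$, and let $\varphi$ be a test function at scale $v$ near $X$, normalized in $L^1$. The retarded solution $\Phi$ of $\Box\Phi=-\varphi$ is supported within $O(v)$ of the future cone of $X$, and satisfies $|\nabla^m\Phi(Y)|\lesssim v^{-1-m}(v+|Y-X|)^{-1}$. As in \eqref{taylor},
\[
\Big|\int g(\Phi-\mathcal T\Phi)\Big|\la v^{-\kappa}d^{-1}.
\]
The $O^*$ terms in \eqref{moments} obey the same bound, and the terms with a given $\sigma$ generate a multipole wave of order $\sigma+1$. Since $\int w\varphi=\int g\Phi$ and $w\in S^\kappa$, the waves of order less than $\kappa$ vanish. Call the remaining one $h$. By interpolation, $w-h$ satisfies the bounds of $S^{\kappa+1}$ on $\{d\ge cv\}$, for each $c>0$. The last claim of the proposition follows from the last claim of Lemma \ref{sep}.

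It remains to treat $z=\chi_j(w-h)$, in the coordinates of the $j$-th ray. It is supported in a narrow cone, and $|\Box z|\la\jx^{-\kappa-3}$. We must show $|z|\la\jx^{-\kappa-1}$.

Fix a point with $|x|=r$. Translate time and rescale, so that the point has $t=0$ and $|x|=1$. Let $\varphi$ be supported near it, and let $\Phi$ be the retarded solution as above. Near the axis, $\Phi$ is a free wave supported in $|t|\le3$. For an orthonormal basis $H$ of degrees $l<\kappa$, consider the free wave
\[
\Psi=\sum_H\int a_H(t-\omega\cdot x)H(\omega)\,d\omega.
\]
On the axis, $H(\partial)\Psi=(-1)^la_H^{(l)}$. Choose $a_H$, vanishing for $s<-3$, so that this equals $H(\partial)\Phi$. Then $\Phi-\Psi=O(|x|^\kappa)$ at the axis, by the wave equation. For $s>3$, $a_H$ is a polynomial of degree less than $l$. Hence $\Psi$ vanishes for $|t|>|x|+3$, and $|\Psi|\lesssim\jx^{\kappa-2}$.

The supports of $z$ and $\Phi-\Psi$ meet in a compact set, on which the original time is comparable to that of our point. Therefore
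\[
\Big|\int z\varphi\Big|=\Big|\int(\Phi-\Psi)\Box z\Big|\la r^{-\kappa-1}\Big(\log r+\int_{|x|>1}|x|^{-4}\,dx\Big).
\]
Interpolation completes the proof. \qed

\section{The Radiation Tail}\label{sec3}

\begin{proposition}\label{obs}
Let $\phi$ be a static multipole wave of order $k$, with $\phi_1\ne0$.
\begin{itemize}
\item[(i)] If $K[\phi^p]$ is elementary, then $\phi=\phi_1$.
\item[(ii)] Let $h$ be a multipole wave as in Proposition \ref{lead}. If $K[\phi_1^{2q}h]$ is elementary, then $h$ is static and $h=h_1$.
\end{itemize}
\end{proposition}

We work in the rest frame of the first ray. Thus $\xi_1=0$, $b_1=1$, and $\phi_1=H(x)r^{1-2k}$ with $r=|x|$. The spatial axes will be chosen generically. We denote coordinates by $x^1,x^2,x^3$, and write $X^2=|x|^2-t^2$.

\subsection{A Pencil of Complex Null Planes}

Put
\[
a=t-x^3,\qquad\lambda=t+x^3,\qquad z=x^1+ix^2,\qquad\tilde z=x^1-ix^2.
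\]
In a stereographic coordinate $\zeta$ for $\omega$,
\[
s_\zeta:=(1+|\zeta|^2)(t-\omega\cdot x)=a-\zeta z-\bar\zeta\tilde z+|\zeta|^2\lambda.
\]
Let $\eta=z-\bar\zeta\lambda$ and $\tilde\eta=\tilde z-\zeta\lambda$. On the plane $s_\zeta=0$, the functions $(\lambda,\eta,\tilde\eta)$ are coordinates, and $X^2=\eta\tilde\eta$. Let $f$ be a product of static multipoles, of degree $-m-2$. Differentiating \eqref{K}, we see that $\partial_\zeta^{m-1}[(1+|\zeta|^2)^{m-2}K[f]]$ is a nonzero constant multiple of
\begin{equation}\label{J}
\int_{\Sph^3}f\,\eta^{m-1}\delta(s_\zeta)=C\int_{\lambda^2+|\eta|^2=1}f\,\eta^{m-1}.
\end{equation}
The right side is holomorphic in $\zeta$ and $\bar\zeta$, regarded as independent small variables. Let $J[f](\zeta)$ be its value at $\bar\zeta=0$. It is an integral over a cycle in the complex null plane $\Sigma_\zeta=\{a=\zeta z\}$. We record two properties.
\begin{itemize}
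\item If $K[f]$ is elementary, then $J[f]$ is rational. Indeed, the logarithms in \eqref{elem} acquire coefficients of degree at most $m-2$ in $\zeta$, so they disappear after $m-1$ derivatives.
\item $J[\partial_tf]=\partial_\zeta J[f]$. This follows by integrating by parts in \eqref{J}, because $\partial_\zeta s_\zeta=-\eta$, while $\partial_ts_\zeta=1$ and $\partial_t\eta=0$ at $\bar\zeta=0$.
\end{itemize}

Let $\nu=\frac12(1,i,0)$. We have $r_j^2=X^2+t_j^2$. On $\Sigma_\zeta$, the coefficient of $\lambda$ in $2t_j$ is
\[
\beta_j(\zeta)=\gamma_j\big(1-\xi_j^3-2\zeta\,\xi_j\cdot\nu\big).
\]
Thus $\beta_1=1$. For generic axes, the other $\beta_j$ vanish at distinct points $\zeta_j\ne0$.

For large $\zeta$, put $\epsilon=1/\zeta$ and use the coordinates $(a,\tilde z,x^3)$ on $\Sigma_\zeta$. Then
\begin{equation}\label{far}
r^2=(x^3)^2+\epsilon a\tilde z,\qquad\eta^{m-1}\,d\lambda\,d\eta\,d\tilde\eta=\pm2\epsilon^m a^{m-1}\,da\,d\tilde z\,dx^3.
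\end{equation}

\subsection{The Two-Body Terms}

\begin{lemma}\label{two}
Let $j\ne1$, and let $h_j\ne0$ be a static multipole of order $k'$ on the $j$-th ray. As a function of $\beta=\beta_j(\zeta)$, $J[\phi_1^{2q}h_j]$ continues to $|\arg\beta|<2\pi$. As $\beta\to\infty$ in closed subsectors,
\[
J[\phi_1^{2q}h_j]=(C+o(1))\,\beta^{\frac32-q-k'},
\]
where $C\ne0$ for generic axes.
\end{lemma}

\begin{proof}
Let $\varepsilon_\pm$ be the two complex null vectors of $\mathbb C^3$ orthogonal to $\xi_j$, up to scale. On functions of $x_j$ alone, $\partial_t$ is a nonzero multiple of the $x_j$-derivative along $\xi_j$. So $h_j$ is a combination of the functions
\[
\partial_t^{k'-1-M}\big[(\varepsilon_\pm\cdot x)^Mr_j^{-2M-1}\big],\qquad0\le M<k'.
\]
Since $\phi_1$ is independent of $t$, it suffices to study
\[
J_M=J[\phi_1^{2q}(\varepsilon\cdot x)^Mr_j^{-2M-1}],\qquad\varepsilon=\varepsilon_\pm.
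\]
Here $m=n+2q-1$, where $n=2q(k-1)+M$.

Let $A_y=r^2+y\,r_j^2$ on $\Sigma_\zeta$. Write $\langle G\rangle_A=\int Ge^{-A}$ for the Gaussian integral, which is $(\det A)^{-1/2}$ times a polynomial in $A^{-1}$. For small $\zeta$, Feynman's formula gives
\[
J_M=C\int_0^\infty y^{M-\frac12}\big\langle H^{2q}(\varepsilon\cdot x)^M\eta^{m-1}\big\rangle_{A_y}\,dy.
\]
The linear form $t_j-\beta t$ does not involve $\lambda$, and it has Minkowski square $2\gamma\beta-1-\beta^2$, where $\gamma=\gamma_j=\cosh\chi$. Completing the square in $\lambda$, we find
\[
\det A_y=C(1+y)(1+e^\chi\beta y)(1+e^{-\chi}\beta y).
\]
Rotating the contour to $\arg y=-\frac12\arg\beta$ continues $J_M$ to $|\arg\beta|<2\pi$.

Now use the coordinates \eqref{far}. On the rotated contour, $|\det A_y|\simeq(1+|y|)(|\epsilon|+|y|)^2$ and $\|A_y^{-1}\|\lesssim(|\epsilon|+|y|)^{-1}$. So the integrand is bounded by
\[
|\epsilon|^m|y|^{M-\frac12}(|\epsilon|+|y|)^{-n-q}.
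\]
Substitute $y=y'/\beta$, and rescale $(a,\tilde z)$ by $\epsilon^{-1/2}$. In the limit $\epsilon\to0$, the variable $x^3$ decouples, and $H^{2q}(\varepsilon\cdot x)^M$ becomes $H(\nu)^{2q}(\varepsilon\cdot\nu)^M\tilde z^n$. With $\kappa=\gamma\,\xi_j\cdot\nu$, what remains is $\langle(a\tilde z)^na^{2q-2}\rangle_{B_1}$, where
\[
B_\mu=\mu\,a\tilde z-\frac{y'}{2\kappa}\big[(\gamma a-\kappa\tilde z)^2-a^2\big].
\]
The factor $(a\tilde z)^n$ is produced by $(-\partial_\mu)^n$, and a two-dimensional Gaussian integration gives
\[
\langle a^{2q-2}\rangle_{B_\mu}=C(\kappa y')^{q-1}\big[(\mu+e^\chi y')(\mu+e^{-\chi}y')\big]^{\frac12-q}.
\]
The last factor is completely monotone in $\mu$. So the limiting integral over $y'>0$ has an integrand of one sign, and is not zero. By dominated convergence,
\[
J_M=\zeta^{-M}\beta^{\frac12-q}\Big(C_M\,H(\nu)^{2q}(\xi_j\cdot\nu)^{2q-2}\Big(\frac{\varepsilon\cdot\nu}{\xi_j\cdot\nu}\Big)^M+o(1)\Big),\qquad C_M\ne0.
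\]
By Cauchy's estimates, this may be differentiated $k'-1-M$ times. Since $\nu\cdot\nu=0$, the product $(\varepsilon_+\cdot\nu)(\varepsilon_-\cdot\nu)$ is a nonzero multiple of $(\xi_j\cdot\nu)^2$. Hence the constant $C$ in the statement is $H(\nu)^{2q}$ times a nonzero Laurent polynomial in $\varepsilon_+\cdot\nu/\xi_j\cdot\nu$, times nonzero factors. It is nonzero for generic axes.
\end{proof}

\subsection{The Many-Body Terms}

\begin{lemma}\label{many}
Let $f=G\prod_jr_j^{-n_j}$ have degree $-m-2$, where $G$ is a polynomial. Let $n\ge\max(n_1,1)$. For generic axes, $J[f]$ continues along every path that avoids a certain finite set. Along any such path that ends with a ray to infinity,
\[
J[f]=O\big(|\zeta|^{-m+\frac{n-1}2}\log^2|\zeta|\big).
\]
\end{lemma}

\begin{proof}
The integral \eqref{J} is a period of a closed, two-valued $2$-form on the complement of the conics $C_j=\{r_j^2=0\}$ in the projective plane of $\Sigma_\zeta$. We first show that these conics have normal crossings for generic $\zeta$.

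Let $p_j=\gamma_j(1,\xi_j)$. The normal to the cone $r_j^2=0$ at $X$ is $N_j=X-t_jp_j$. It is null, and orthogonal to $X$ and to $p_j$. So $C_j$ is smooth unless $\beta_j=0$.

Let $\mathcal E\subset\mathbb{CP}^3$ consist of the points that lie on three of the cones, or on two of them and on $X^2=0$. A point of the first kind satisfies $t_i=\pm t_j=\pm t_k$. These equations define a real line, because three distinct points of the hyperboloid $X^2=-1$ are never collinear. No cone contains a real line. A point of the second kind satisfies $t_i=t_j=X^2=0$. Thus $\mathcal E$ is finite, and has no real point.

Suppose $C_i$ and $C_j$ are tangent at $X\notin\mathcal E$. Then $N_i$, $N_j$ and the normal to $\Sigma_\zeta$ are linearly dependent null vectors in the nondegenerate $3$-space $X^\perp$. So two of them are parallel. But $N_i\cdot N_j=t_i^2(1\pm p_i\cdot p_j)\ne0$, and therefore $\beta_i\beta_j=0$.

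For generic axes, neither $a$ nor $z$ vanishes on $\mathcal E$. We thus have normal crossings for all but finitely many $\zeta$. The cycle can be transported by an isotopy along any path avoiding these values, and this continues $J[f]$.

At $\epsilon=0$, the conic $C_1$ degenerates to the double line $L=\{x^3=0\}$. The other conics still have normal crossings. They meet $L$ transversally, at distinct points where $a\tilde z\ne0$. Near such a point, use the coordinates $\sigma=\tilde z/a$ and $\mu=x^3/\sqrt{a\tilde z}$. There $C_1=\{\mu^2+\epsilon=0\}$ and $C_j=\{\sigma=\psi(\mu,\epsilon)\}$. A cut-off translation in $\sigma$ preserves $C_1$ and turns $C_j$ into $\{\sigma=\text{const}\}$. Away from $L$, the family is smoothly trivial. So, after diffeomorphisms that are smooth up to $\epsilon=0$ and that preserve $L$ and $C_1$, we may assume the following. For $j\ne1$, the $C_j$ do not depend on $\epsilon$, and they are unions of fibers in a tubular neighborhood of $L$.

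Let $\epsilon$ go from a small $\epsilon_0$ to $0$ along a ray. We transport the cycle by dilating the fiber coordinate $x^3$. The factor is $(\epsilon/\epsilon_0)^{1/2}$ near $C_1(\epsilon_0)$, and $1$ near the boundary of the neighborhood. In between, its logarithm is linear in $\log|x^3|$. (Homogeneous coordinates are normalized to unit length.) On the resulting cycle,
\[
|r_j^2|\gtrsim1\quad(j\ne1),\qquad|r^2|\gtrsim|x^3|^2+|\epsilon|.
\]
Its area is $O(\log^2|\epsilon|)$ in a metric that is comparable, near $L$, to the metric of $L$ plus $|dx^3|^2/(|x^3|^2+|\epsilon|)$. By \eqref{far}, the form has size
\[
\lesssim|\epsilon|^m(|x^3|^2+|\epsilon|)^{\frac{1-n}2}\le|\epsilon|^{m+\frac{1-n}2}
\]
in this metric. The lemma follows.
\end{proof}

\subsubsection{Proof of Proposition \ref{obs}(i)}

Suppose $\phi_2\ne0$. Follow the ray from $0$ through $\zeta_2$ to infinity, avoiding the exceptional points by small semicircles. Do this in two ways, which differ only in the side on which we pass $\zeta_2$. Along both paths, all $|\arg\beta_j|<2\pi$. The final values of $\arg\beta_2$ differ by $2\pi$, and the other $\arg\beta_j$ agree. As $J[\phi^p]$ is rational, its two continuations coincide.

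Now expand
\[
\phi^p=\phi_1^p+p\sum_{j\ne1}\phi_1^{2q}\phi_j+f'.
\]
The function $J[\phi_1^p]$ is entire, since $C_1$ is smooth for all finite $\zeta$. By Lemma \ref{two}, the two continuations of the middle sum differ by a term of size $\simeq|\zeta|^{\frac32-q-k}$. Lemma \ref{many}, with $m=pk-2$ and $n=(p-2)(2k-1)$, bounds both continuations of $J[f']$ by $|\zeta|^{2-q-2k}\log^2|\zeta|$. This is smaller, which is a contradiction. \qed

\subsection{Time-Dependent Multipoles}

Let $\pi_l$ be the projection onto spherical harmonics of degree $l$. Let $\Lambda$ be the operator equal to $l+\frac12$ on its range, so that $\Lambda^2=\frac14-\Delta_{\Sph^2}$. Let $\mathcal F$ be the space of functions \eqref{elem}, with no restriction on degrees. Let $P_l$ and $Q_l$ be the Legendre functions.

\begin{lemma}\label{parity}
If $f_1,f_2\in\mathcal F$ and $f_1-\Lambda f_2$ is a polynomial, then $f_1$ and $f_2$ are polynomials.
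\end{lemma}

\begin{proof}
A nonzero polynomial in $\Lambda^2$ annihilates the coefficients of the logarithms. After applying it, we may assume that $f_1$ and $f_2$ are rational.

Consider one term $f=P'b_j^{-n}$ with $j\ne1$. Take the polar axis along $\xi_j$, and put $\alpha=1/|\xi_j|>1$. Then $f$ has finitely many azimuthal modes $f_M$. Applying $|M|$ raising or lowering operators turns $f_M$ into a rational function of $\omega^3$, whose only pole is at $\alpha$. Recall Neumann's formula
\[
\int_{-1}^1\frac{P_l(c)}{\alpha-c}\,dc=2Q_l(\alpha).
\]
Differentiate it in $\alpha$, and use Legendre's equation. For a complex null vector $e$ and large $l$, we obtain
\[
\int f\,(e\cdot\omega)^l\,d\omega=e_3^l\sum_M\frac{l!}{(l+|M|)!}\Big(\frac{e_1+ie_2}{e_3}\Big)^M\big[A_MQ_l(\alpha)+B_MQ_l'(\alpha)\big],
\]
where $A_M$ and $B_M$ are \emph{even} polynomials in $l+\frac12$.

The sequence $Q_l(\alpha)$ has an asymptotic expansion $\rho^ll^{-1/2}(c_0+c_1l^{-1}+\cdots)$, with $c_0\ne0$ and $\rho=\alpha-\sqrt{\alpha^2-1}$. We claim that the expansions of $Q_l$ and $Q_l'$ are linearly independent over rational functions of $l$. Recall that $(\alpha^2-1)Q_l'=l(\alpha Q_l-Q_{l-1})$. So if the claim fails, the expansion of $Q_l/Q_{l-1}$ is that of a rational function $y$, and
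\[
(l+1)\,y(l+1)+\frac l{y(l)}=(2l+1)\alpha.
\]
The non-integer zeros and poles of $y$ then come in pairs $l_0,l_0+1$ of equal order. Hence $y=\rho(1+n'/l+\cdots)$ with an integer $n'$. But the expansion gives $n'=-\frac12$. This proves the claim.

Now pair $f_1-\Lambda f_2$ with $(e\cdot\omega)^l$. The contribution of the $j$-th terms either has identically zero coefficients of $Q_l$ and $Q_l'$, or is asymptotic to a constant times a power of $l$ times $(\rho_j\,e\cdot\xi_j/|\xi_j|)^l$. For generic $e$, these bases are distinct, so the contributions cannot cancel. Therefore, for each $j$ and $M$, we have $A_M^1=(l+\frac12)A_M^2$ and $B_M^1=(l+\frac12)B_M^2$. By parity, all of these polynomials vanish. So $f_1$ and $f_2$ have only finitely many harmonics.
\end{proof}

\subsubsection{Proof of Proposition \ref{obs}(ii)}

Let $k'$ be the order of $h$. In $|t|<r$, the $l$-th harmonic of a free wave of degree $-k'$ solves a second order equation in $t/r$. For $l\ge k'-1$, its solutions are the $(k'-1)$-th derivatives of $P_l$ and $Q_l$. Multipole waves are smooth across the future light cone, so only $P_l$ occurs. Thus, up to finitely many harmonics,
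\[
h=r^{-k'}\sum_lP_l^{(k'-1)}(t/r)\,\pi_lc=\frac1{2\pi}\int\delta^{(k'-1)}(t-\omega\cdot x)\,c(\omega)\,d\omega,
\]
where $\pi_lc=\pi_lh(1,\cdot)/P_l^{(k'-1)}(1)$. We call $c$ the density of $h$.

The density of $1/r_j$ is $1/b_j$. The density of $1/(r_j(t_j+r_j))$ is $-\log b_j$, because $\Delta_{\Sph^2}\log b_j=b_j^{-2}-1$. A derivative with constant coefficients multiplies the density by its symbol at $(1,-\omega)$. Every term in \eqref{mult} is such a derivative of one of these two waves. Hence
\[
c=\sum_j\big(R_j\log b_j+R_j'/b_j\big)\in\mathcal F,
\]
where the polynomial $R_j$ vanishes exactly when $h_j$ is static.

Write $\phi_1^{2q}=Y(x/r)\,r^{-2qk}$, where $Y=H^{2q}$ is even and has degree $2S$, with $S=q(k-1)$. Here $m=k'+2qk-2$. Let $P_l^{(-n)}$ be the $n$-fold primitive of $P_l$ from $-1$, and let $l$ be large. By the Funk--Hecke formula, $\int(t-\omega\cdot x)_+^{m-2}Y_l(\omega)\,d\omega$ vanishes for $|t|\ge r$ whenever $Y_l$ is a harmonic of degree $l$. For $|t|<r$, it is a constant, independent of $l$, times $r^{m-2}P_l^{(1-m)}(t/r)Y_l(x/r)$. We compute \eqref{K} on the cylinder $r=1$ and integrate by parts in $t$. With $n=qk-1\ge S$, this gives
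\[
\pi_lK=C\sum_{|s|\le S}\Big(\int_{-1}^1P_l^{(-n)}P_{l-2s}^{(-n)}\Big)\,\pi_lY\pi_{l-2s}c.
\]
By Plancherel's theorem and the Weber--Schafheitlin integral \cite[\S13.41]{Wat}, the integral is a nonzero constant times $\varphi_s(\Lambda)/\Lambda$, where $\Lambda=l+\frac12$ and
\[
\varphi_s(\Lambda)=\frac{(-1)^s\Lambda}{(n+s)!\,(n-s)!}\prod_{|i|\le n}\frac1{\Lambda-s+i}.
\]
Note that $\varphi_{-s}(-\Lambda)=\varphi_s(\Lambda)$. Interpolate the values $\varphi_s(\Lambda)$ at the nodes $(\Lambda-2s)^2$, $|s|\le S$. By this symmetry, the coefficients of the Lagrange polynomial are even rational functions of $\Lambda$. Their poles are at integers. Let $N_0(\Lambda^2)$ be their least common denominator. We obtain a differential operator $D$, which is a combination of the operators $\Lambda^{2i}Y\Lambda^{2i'}$, such that for all $l$,
\[
\pi_lD\pi_{l-2s}=N_0(\Lambda^2)\,\varphi_s(\Lambda)\,\pi_lY\pi_{l-2s}.
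\]
Hence $\Lambda N_0(\Lambda^2)K$ and $CDc$ differ by a polynomial. Both $N_0(\Lambda^2)K$ and $Dc$ lie in $\mathcal F$. By Lemma \ref{parity}, $Dc$ is a polynomial.

For $j\ne1$, the coefficient of $\log b_j$ in $Dc$ is $DR_j$, so $DR_j=0$. Suppose $R_j\ne0$, and let $l'$ be its top harmonic degree. Then $\pi_{l'+2S}DR_j$ is a nonzero multiple of $\pi_{l'+2S}(Y\pi_{l'}R_j)$, since $N_0\varphi_S$ does not vanish at half-integers. This harmonic is not zero, because on the irreducible cone $x\cdot x=0$ it equals a product of nonzero polynomials. So $R_j=0$ for all $j\ne1$. By the last statement of Proposition \ref{lead}, $h$ is static.

Finally, if $h_j\ne0$ for some $j\ne1$, then Lemma \ref{two} and the two paths used in part (i) show that $J[\phi_1^{2q}h]$ is not rational. So $h=h_1$. \qed

\section{Proofs of the Main Results}\label{sec4}

\subsection{Vanishing to Infinite Order}

\begin{lemma}\label{uc}
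Let $w$ be $u$ or $\partial_tu$, in any inertial frame. If $w\in S^\kappa$ for all $\kappa$, then $w\equiv0$.
\end{lemma}

\begin{proof}
By assumption, $w$ decays rapidly in $\{d\gtrsim|X|,\ t\ge0\}$. We first extend this to $\{t\le0,\ v\ge T'\}$. Let $\Omega$ denote the rotation fields.

We claim that $\Omega^\alpha\nabla^mu=O(r^{-1+\epsilon})$ in this region. If this is known for fewer rotations, then $\Omega^\alpha\nabla^mu=O(r^\epsilon)$, and so $\Omega^\alpha\nabla^mF(u)=O(r^{-4+\epsilon})$. Kirchhoff's formula from $t=0$, where Proposition \ref{reg} applies, then proves the claim.

Let $W=rw$. By interpolation on spheres, the bound
\[
|\Omega^\alpha W|\lesssim r^{\frac12-i}v^{-n}\quad\text{for all }\alpha,n
\]
holds for $i=0$. Assume it for some $i$. We have
\[
(\partial_t-\partial_r)(\partial_t+\partial_r)W=(r^{-2}\Delta_{\Sph^2}+V)W.
\]
By \eqref{radfield} and \eqref{lin}, $(\partial_t+\partial_r)W$ tends to zero, in distributions, at past null infinity. Integrate from there along $v=\text{const}$. Then integrate from $t=0$ along $t-r=\text{const}$, where $r$ changes by at most a factor of two. This gives the bound for $i+1$.

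Hence $w$ and, by interpolation, its derivatives decay rapidly in the region $\mathcal D=\{f>0\}$, where $4f=|x|^2-(t-T')^2$ and $T'$ is large.

We now use \cite[Proposition 2.5]{AS}. It states that if $\Theta=\Theta(f)$ is decreasing and $G=-(f\Theta')'$, then
\[
\frac18\int e^{-2\Theta}|\Theta'|^{-1}|\Box w|^2\ge\int e^{-2\Theta}\Big(f|\Theta'|G-\frac12(fG)'\Big)w^2
\]
on relatively compact subdomains of $\mathcal D$, up to an explicit boundary flux that is quadratic in $(w,\nabla w)$. Take $e^{-\Theta}=f^a(1+f)$ with $a\ge1$. The flux vanishes as we exhaust $\mathcal D$, because the weight vanishes on the cone and $w$ decays rapidly. Since $G=(1+f)^{-2}$ and $|V|^2\lesssim(1+f)^{-3}$, we get
\[
\Big(a-\frac12\Big)\int_{\mathcal D}f^{2a}w^2\le\frac1{8a}\int_{\mathcal D}f^{2a+1}(1+f)^2V^2w^2\le\frac Ca\int_{\mathcal D}f^{2a}w^2.
\]
For large $a$, this forces $w=0$ on $\mathcal D$. So the Cauchy data of $w$ vanish on $t=T'$, and $w\equiv0$.
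\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Apply Proposition \ref{lead} repeatedly to $u$. Either $u\in S^\kappa$ for all $\kappa$, and then $u\equiv0$ by Lemma \ref{uc}, or $u-\phi\in S^{k+1}$ for a multipole wave $\phi\ne0$ of order $k$. If $u(0,x)$ is not $o(|x|^{-1})$, then $k=1$, and $\phi$ is static by definition. If $N=1$, it is static by Proposition \ref{lead}.

Assume that $\phi$ is static, with $\phi_1\ne0$. Proposition \ref{tail} applies to $g=F(u)$ and $f=c_p\phi^p$. By Proposition \ref{obs}(i), $\phi=\phi_1$.

Pass to the rest frame of the first ray, and apply Proposition \ref{lead} repeatedly to $w=\partial_tu$. Suppose we reach a nonzero leading term $h$, of order $k'$. Then Proposition \ref{tail} applies to $g=F'(u)w$ and $f=pc_p\phi_1^{2q}h$. By Proposition \ref{obs}(ii), $h=H'(x)|x|^{1-2k'}$ for some $H'\ne0$. Thus, near the first ray,
\[
|\partial_tu-h|\la|x|^{-k'-1}.
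\]
Choose $x$ in a fixed direction where $H'\ne0$, with $|x|=R^{1/(2k')}$. Integrating over $R\le t\le2R$ gives $|u(2R,x)-u(R,x)|\gtrsim R^{1/2}$. This contradicts the boundedness of $u$.

Hence $w\in S^\kappa$ for all $\kappa$, and $\partial_tu\equiv0$ by Lemma \ref{uc}. \qed

\subsection{Proof of Theorem \ref{thm2}}

Extend the curves $y_j$ to all times, with speed less than one, and define $d$ as in Section \ref{sec2}.

\begin{lemma}\label{ptw}
If $T$ is large, a multi-soliton satisfies $|u|\lesssim d^{-1}$ on $\U_T$.
\end{lemma}

\begin{proof}
Let $\|V\|_{\mathcal K}$ be the supremum of $\int|V|\,|y-y_0|^{-1}dy$ over $y_0\in\R^3$ and over the future cones in $\U_T$, viewed as graphs over $\R^3$. Since $d(X)\lesssim d(Y)+|y-x|$ for $Y$ on the cone of $X$,
\begin{equation}\label{kato}
|\A(V/d)|\lesssim\|V\|_{\mathcal K}/d.
\end{equation}
The energy flux controls the $\dot H^1(\R^3)$ norm of the trace on a cone. By the Hardy and Sobolev inequalities,
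\[
\|z^4\|_{\mathcal K}\lesssim\big(\|\nabla z(t_0)\|_{L^2}+\|\Box z\|_{L^1L^2}\big)^4.
\]

For $n\le t<n+1$, put $\varepsilon=u-U_n$. Then $|u|\lesssim d^{-1}+|\varepsilon|$. By standard Strichartz perturbation theory, $\|\Box\varepsilon\|_{L^1([n,n+1];L^2)}\to0$. Let $\chi$ be the indicator function of $\{d\le\rho\}$. A cone meets this set in $O(\rho)$ unit time slabs. So for fixed $\rho$, $\|\chi\varepsilon^4\|_{\mathcal K}\to0$ as $T\to\infty$.

For large $t_1$, let $z$ be the small global solution of \eqref{eq} that has the Cauchy data of $u-U_{t_1}$ at time $t_1$. Both $\|z\|_{L^5L^{10}}$ and $\|z^4\|_{\mathcal K}$ tend to zero as $t_1\to\infty$. Write
\[
F(u)-F(z)=(V_1+V_2)(u-z),\qquad|V_1|\lesssim d^{-4},\quad|V_2|\lesssim\varepsilon^4+z^4.
\]
On $\U_T\cap\{t\le t_1\}$, the function $y=u-z$ solves
\[
y=y_0+\A\Big[\mathbf 1_{t<t_1}\big(\chi V_2y+(1-\chi)(F(z+y)-F(z))\big)\Big].
\]
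Here $y_0$ is the sum of $\A[\mathbf 1_{t<t_1}\chi V_1(u-z)]$ and the free evolution of the data of $U_{t_1}$.

Each travelling wave $Q$ satisfies $Q=\A F(Q)$. So the free evolution of its data is $\A[\mathbf 1_{t>t_1}F(Q)]=O(d^{-1})$. Also,
\[
|V_1(u-z)|\lesssim d^{-5}+d^{-1}(\varepsilon^4+z^4).
\]
By \eqref{kato}, $|y_0|\le C_0/d$, with $C_0$ independent of $\rho$ once $T$ and $t_1$ are large.

On the ball $\{|y|\le2C_0/d\}$, the right side of the equation for $y$ has Lipschitz constant
\[
\lesssim\|\chi\varepsilon^4\|_{\mathcal K}+\|z^4\|_{\mathcal K}+C_0^4\rho^{-2}.
\]
Choose $\rho$ large, and then $T$ and $t_1$ large. The equation then has a solution in the ball. By uniqueness in $L^5_{\mathrm{loc}}L^{10}$, this solution is $u-z$. Now let $t_1\to\infty$.
\end{proof}

Suppose that \eqref{Rm} holds. Condition \eqref{Rp} follows from $\mathfrak e(\tau)\to0$. So Proposition \ref{reg} applies, and the stress-energy tensor satisfies $T^{\mu\nu}=O(t^\epsilon d^{-4})$ near the rays. Put
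\[
E_j=\int\chi_jT^{00}\,dx,\qquad P_j=\int\chi_j\,(T^{0i})_{i}\,dx,\qquad Z_j=\int\chi_j\,x\,T^{00}\,dx.
\]
The conservation laws give
\[
\dot E_j,\ \dot P_j=O(t^{-2+\epsilon}),\qquad\dot Z_j=P_j+O(t^{-1+\epsilon}),\qquad Z_j=E_jy_j+O(t^\epsilon).
\]
By Pohozaev's identity, $E_j=\frac13\gamma_j\|\nabla Q_{j,t}\|_{L^2}^2+o(1)$. This is bounded below, by Sobolev's inequality. Hence $y_j=\xi_jt+O(t^\epsilon)$, and $u$ satisfies the hypotheses of Theorem \ref{thm1}. As $u\not\equiv0$, it has a leading term $\phi$. We claim that $\phi$ is static.

In case (a), Lemma \ref{ptw} and the convergence to $U_t$ give
\[
\int\chi_1F(u)\,dx=4\pi\gamma_1^{-1}c(Q_{1,t})+o(1).
\]
If $\phi$ had order at least two, then $|u|\la d^{-2}$ for $t\ge0$. Testing $F(u)=-\Box u$ against $R^{-1}\chi_1\varphi(t/R)$ would show that the averages of this integral tend to zero. This contradicts (a). So $\phi$ has order one, and is static.

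In case (b), the formula $Q=(4\pi|x|)^{-1}*F(Q)$ gives, uniformly,
\[
Q_{j,\tau}=H_{j,\tau}(x)|x|^{1-2k}+O(|x|^{-k-1}),
\]
with $H_{j,\tau}$ harmonic of degree $k-1$. The rate in (b) means that $R^k(u-U_R)(R,Rx)\to0$ in $L^6$. So along a sequence, and off the points $\xi_j$, $R^ku(R,Rx)$ converges to the value at $t=1$ of a static multipole wave of order $k$ with $H_1\ne0$. By homogeneity and analyticity, this wave is $\phi$.

In both cases, Theorem \ref{thm1} shows that $u$ is a single travelling wave. This contradicts $N\ge2$. \qed

\end{document}
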